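# Common perpendiculars and hyperbolic manifolds of minimal diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, the least diameter of a closed real or complex hyperbolic manifold of large volume is asymptotic to the radius of a ball of that volume. The extremal manifolds are abelian covers of much smaller arithmetic manifolds. We find them by counting common perpendiculars with congruence conditions and by using the equidistribution of rational points. We also show that the diameters of the finite covers of a closed hyperbolic 3-manifold, with any Riemannian metric, determine its volume entropy.

## 1 Introduction

This paper solves the minimal diameter problem asymptotically for real and complex hyperbolic manifolds (Theorems 1.1 and 1.2). A closed manifold of diameter $d$ is the image of a ball of radius $d$ in its universal cover, and the problem is whether its volume can be nearly that of the ball. For regular graphs, this was settled by Bollobás and Fernandez de la Vega [BF]. For hyperbolic surfaces, it was settled by Budzinski, Curien and Petri [BCP] by gluing pairs of pants at random; see also the recent work of Cai and Luo [CL] on finite covers.

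In higher dimensions, a spectral gap gives diameters that are logarithmic in the volume [Bro], but this argument loses a factor of two even when the gap is optimal. To our knowledge, the best constant was not known in any dimension at least three. We claim no priority for hyperbolic surfaces.

Let $X$ be the real hyperbolic space $\mathbb H^n_{\mathbb R}$ or the complex hyperbolic space $\mathbb H^n_{\mathbb C}$, with $n\ge2$ and maximal sectional curvature $-1$. Its volume entropy $h$ is $n-1$ or $2n$ respectively. Let $V_X(d)$ be the supremum of the volumes of the closed manifolds with universal cover $X$ and diameter at most $d$.

**Theorem 1.1.** *Let $X=\mathbb H^n_{\mathbb R}$. There exists $C>0$ such that, for all large $d$,*
$$d^{-C}\,e^{(n-1)d}\le V_X(d)\le C\,e^{(n-1)d}.$$

Equivalently, the least diameter of a closed hyperbolic $n$-manifold of volume at least $v$ is $\frac{\ln v}{n-1}+O(\ln\ln v)$.

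**Theorem 1.2.** *Let $X=\mathbb H^n_{\mathbb C}$. There exists $C>0$ such that, for all large $d$,*
$$e^{2nd-C\sqrt{d\ln d}}\le V_X(d)\le C\,e^{2nd}.$$

The upper bounds are the volumes of balls. The lower bounds can be achieved among the covers of a given manifold, as the next two results show. For a closed Riemannian manifold $M$, let $\Delta_M(d)$ be the largest degree of a connected cover of $M$ with diameter at most $d$.

**Theorem 1.3.** *Let $M$ be a closed manifold with universal cover $X$, whose fundamental group is commensurable with a congruence lattice having infinite abelianisation. Then, as $d\to+\infty$,*
$$\ln\Delta_M(d)=h\,d+O(\sqrt{d\ln d}).$$

The hypothesis holds for the closed complex hyperbolic manifolds defined by Hermitian forms over CM fields [Kaz; BW, Chap. VIII]. These exist in every dimension, so Theorem 1.2 follows. It also holds for the closed arithmetic real hyperbolic manifolds of dimension $n\ne3,7$ [Mil, LM].

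**Theorem 1.4.** *Let $M$ be a closed Riemannian manifold with volume entropy $h$. Assume that $\pi_1M$ is a nonelementary hyperbolic group, and that one of its finite index subgroups splits nontrivially over a separable quasiconvex subgroup. Then*
$$\lim_{d\to+\infty}\frac{\ln\Delta_M(d)}{d}=h.$$

This applies whenever $\pi_1M$ is nonelementary, hyperbolic and virtually compact special [HW, Wis]. By [Ago], it applies to every Riemannian metric on a closed hyperbolic 3-manifold.

We follow Parkkonen and Paulin [PP1] in counting common perpendiculars. They identify arithmetic objects satisfying congruence conditions with common perpendiculars, and obtain their number and equidistribution from the geodesic flow. In Section 4, we attach to each common perpendicular from a point to an arithmetic hyperplane the integral vectors of the hyperplanes that it crosses. Their residues modulo a small prime form a homology class, which usually determines the perpendicular. So the geometric count produces nearly $e^{hR}$ homology classes of length about $R$. Section 3 turns these classes into an abelian cover of diameter about $R$.

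Complex hyperbolic space has no totally geodesic real hyperplanes. In Sections 5 and 6, we replace them by the translates of one harmonic form under an equidistributed set of rational points. Section 7 proves Theorem 1.4.

Several other ideas are borrowed. The hyperplanes are Millson's [Mil]. Lemma 3.1 is the covering argument for linear codes [Coh], and large abelian lifts of graphs appear in [ACKM]. Translating a cohomology class by the commensurator is a known way to produce many classes [Ven]. The kernel of Section 5 is of the kind studied in [FH], and Lemma 6.1 is the Halász–Montgomery argument [Mon].

## 2 A reminder on lattices in rank one

The letters $C,c,\kappa$ denote positive constants that may change from line to line. They never depend on the parameters $R,j,q$ below.

Let $G$ be the identity component of the isometry group of $X$, let $o\in X$, and write $|g|=d(o,go)$. The spheres of radius $r$ have area $a(r)=a_0e^{hr}(1+O(e^{-2r}))$. Let $\Gamma$ be a torsion-free cocompact lattice in $G$. By comparing volumes, we have
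$$\operatorname{Card}\{\gamma\in\Gamma: d(x,\gamma o)\le r\}\le Ce^{hr},\qquad \operatorname{Card}\{\gamma\in\Gamma: r/2\le|\gamma|\le r\}\ge ce^{hr},\tag{1}$$
the first for all $x\in X$ and $r\ge0$, the second for large $r$.

We use the following case of the counting theorem for common perpendiculars.

**Theorem 2.1** [PP2]. *Let $\Pi$ be a hyperplane of $\mathbb H^n_{\mathbb R}$ whose stabiliser in $\Gamma$ acts cocompactly on it. The number of hyperplanes of $\Gamma\Pi$ at distance at most $R$ from $o$ is asymptotic to $ce^{hR}$.*

Let $\mathbf G$ be an absolutely almost simple, simply connected group over a number field $K$, with a surjective morphism $\mathbf G(K\otimes\mathbb R)\to G$ having compact kernel. A lattice in $G$ is a *congruence lattice* if it contains the image of a congruence subgroup of $\mathbf G(K)$. The uniform spectral gap of [BS, Clo], together with [Bro], gives the next result.

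**Theorem 2.2.** *If $\Gamma$ is a congruence lattice, then every congruence lattice $\Gamma'\subset\Gamma$ satisfies $\operatorname{diam}(\Gamma'\backslash X)\le C(1+\ln[\Gamma:\Gamma'])$.*

We endow $\Gamma\backslash G$ with its invariant probability measure and with a metric induced by a left-invariant Riemannian metric on $G$. We write $\pi(g)F(u)=F(ug)$. For a smooth function $F$ of mean zero, exponential mixing (see for instance [KM]) gives
$$|\langle \pi(g)F,F\rangle|\le C_F\,e^{-\kappa|g|}.\tag{2}$$
We denote by $\|F\|_{\rm Lip}$ the sum of the uniform norm and the Lipschitz constant of $F$.

**Theorem 2.3** (Equidistribution of Hecke points). *Let $\Gamma$ be the image of a torsion-free congruence subgroup of $\mathbf G(K)$. There are finite subsets $\Omega_j$ of $\Gamma\backslash G$, for $j\ge1$, invariant under right multiplication by $\Gamma$, such that*

1. *the kernel $\Gamma_j$ of the action of $\Gamma$ on $\Omega_j$ is a congruence lattice of index at most $e^{Cj}$;*
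2. *for every Lipschitz function $F$,*
$$\Big|\frac1{\operatorname{Card}\Omega_j}\sum_{u\in\Omega_j}F(u)-\int F\Big|\le Ce^{-\kappa j}\|F\|_{\rm Lip}.$$

We recall how this follows from [COU, Clo, GMO]. Let $W$ be the closure of $\Gamma$ in the finite adelic points of $\mathbf G$. Fix a place $\mathfrak p$ where $\mathbf G$ splits, and an element $t$ of a split torus of $\mathbf G(K_{\mathfrak p})$ generating an unbounded group. By strong approximation, we may choose $t_j\in\mathbf G(K)\cap Wt^jW$. Let $\Omega_j=\Gamma\backslash\Gamma t_j\Gamma$. Then $\Gamma_j$ contains the elements of $\Gamma$ that are trivial modulo $\mathfrak p^{Cj}$, which gives (1) of the theorem.

By the cited results, the Hecke operator $T_j$ of $t_j$ has norm at most $Ce^{-\kappa j}$ on the $L^2$ functions of mean zero. It commutes with right translations, so it does not increase Lipschitz constants. Interpolating between these two bounds controls $T_jF-\int F$ uniformly, with a smaller $\kappa$. Its value at the identity is the quantity to be estimated.

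## 3 The diameter of abelian covers

In this section, we reduce the construction of covers to the counting of homology classes.

**Lemma 3.1.** *Let $V$ be a finite vector space over $\mathbb F_p$, and let $S\subset V$ have $N\ge2$ elements. There is a subspace $W$ such that $S+W=V$ and*
$$\operatorname{Card}(V/W)\ge N\,p^{-2-\log_2\log_2N}.$$

**Proof.** Let $p^m\le N<p^{m+1}$. For a uniformly random linear map $\lambda:V\to\mathbb F_p^m$, the expected number of pairs $(x,y)\in S^2$ with $\lambda x=\lambda y$ is
$$N+N(N-1)p^{-m}<2N^2p^{-m}.$$
By the Cauchy–Schwarz inequality, some $\lambda$ maps $S$ onto more than half of $\mathbb F_p^m$. In particular, this $\lambda$ is onto.

Now let $V'$ be a quotient of $V$ in which the complement $U$ of the image of $S$ has density $u$. On average over $z\in V'$, the set $U\cap(U+z)$ has density $u^2$. So for some $z$, the image of $S$ misses a proportion at most $u^2$ of $V'/\mathbb F_pz$.

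Starting from $\mathbb F_p^m$, we repeat this $t=\lceil\log_2\log_2N\rceil$ times. The proportion missed is then less than $2^{-2^t}\le p^{-m}$, hence zero. The last quotient has at least $p^{m-t}$ elements. $\square$

In the next statement, $M'=\Gamma'\backslash Y$ is any closed Riemannian manifold, with universal cover $Y$, base point $o\in Y$ and diameter $d'$.

**Proposition 3.2.** *Let $\chi$ be a morphism from $\Gamma'$ to a vector space over $\mathbb F_p$, taking $N\ge2$ values on $\{\gamma\in\Gamma':|\gamma|\le R\}$. Then $M'$ has an abelian cover with diameter at most $R+2d'$ and degree at least $Np^{-2-\log_2\log_2N}$.*

**Proof.** Apply Lemma 3.1 to $V=\chi(\Gamma')$ and to the set of these $N$ values, and take the cover associated with $\chi^{-1}(W)$. Every deck transformation is represented by some $\gamma$ with $|\gamma|\le R$. So any two points of the fibre over the base point are at distance at most $R$. Every point of the cover is within $d'$ of this fibre. $\square$

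Our morphisms will arise as follows. Let $Z$ be a $\Gamma'$-invariant subset of $Y$ containing $o$, and let $\chi$ be a map from $Z$ to an abelian group such that
$$\chi(\gamma x)=\chi(\gamma o)+\chi(x)\qquad(\gamma\in\Gamma',\ x\in Z).\tag{3}$$
Then $\gamma\mapsto\chi(\gamma o)$ is a morphism on $\Gamma'$. Let $N_\chi(r)$ be the number of values of $\chi$ on $Z\cap B(o,r)$. Every point of $Z\cap B(o,R)$ can be written $\gamma x$ with $x\in Z\cap B(o,d')$ and $|\gamma|\le R+d'$. Therefore
$$\operatorname{Card}\{\chi(\gamma o):\gamma\in\Gamma',\ |\gamma|\le R+d'\}\ge \frac{N_\chi(R)}{N_\chi(d')}.\tag{4}$$

## 4 Counting common perpendiculars modulo a prime

In this section, we prove Theorem 1.1. Here $h=n-1$.

Let $\mathcal O=\mathbb Z[\sqrt2]$, with Galois conjugation $\sigma$, and let
$$f=-\sqrt2\,x_0^2+x_1^2+\dots+x_n^2,$$
with bilinear form $\langle\cdot,\cdot\rangle$. The form $f^\sigma$ is positive definite. We take for $X$ one sheet of $\{f=-1\}$. Let $\Gamma$ be the group of elements of $\operatorname{SO}(f,\mathcal O)$ that preserve $X$ and are trivial modulo $3$. It is a torsion-free cocompact congruence lattice.

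By a *wall* we mean a hyperplane $v^\perp\cap X$ with $v\in\Gamma e_1$. We call $v$ the *vector* of the wall.

**Lemma 4.1.** *Walls with distinct v7ectors are at distance greater than $1$.*

**Proof.** Let $v\neq v'$ be their vectors, and write $v-v'=3w$ with $w\in\mathcal O^{n+1}$. The conjugates of $v$ and $v'$ are unit vectors for $f^\sigma$, so $0<f(w)^\sigma\le4/9$. The norm of $f(w)$ is a nonzero integer, hence $|f(w)|\ge9/4$. Since $2-2\langle v,v'\rangle=9f(w)$, we obtain $|\langle v,v'\rangle|>9$. This number is the hyperbolic cosine of the distance between the walls. $\square$

In particular, the family of walls is locally finite, and each wall has a cocompact stabiliser. A ball of radius $r$ meets at most $Ce^{hr}$ walls. We choose $o$ outside the walls.

The components of the complement of the walls are called *blocks*. They are convex and form finitely many $\Gamma$-orbits. The stabiliser of a block acts cocompactly on its closure. It is therefore convex cocompact and not a lattice, so its critical exponent is less than $h$ [Sul, Tuk]. Hence there exists $\delta<h$ such that the intersection of any block with any ball of radius $r$ is covered by $Ce^{\delta r}$ unit balls.

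Let $R$ be large, and let $L=\frac{2\ln R}{h-\delta}$. Consider the common perpendiculars of length at most $R$ from $o$ to a wall. We call one of them *regular* if each of its closed subsegments of length $L$ meets a wall.

**Lemma 4.2.** *There are at least $ce^{hR}$ regular perpendiculars.*

**Proof.** If $\alpha$ is not regular, there is an integer $t\in[0,R]$ such that $\alpha(t)$ and $\alpha(t+L-1)$ lie in the same block. For a given $t$, we count as follows.

- The point $\alpha(t)$ lies in one of $Ce^{ht}$ unit balls, each of which meets a bounded number of blocks.
- Given this ball, the point $\alpha(t+L-1)$ lies in one of $Ce^{\delta L}$ unit balls.
- Given the second ball, there are at most $Ce^{h(R-t-L)}$ choices for the terminal wall.

So at most $CR\,e^{hR-(h-\delta)L}=CR^{-1}e^{hR}$ perpendiculars are not regular. We conclude by Theorem 2.1. $\square$

Let $\mathcal N(\alpha)$ be the set of vectors of the walls within distance $3L$ of $\alpha$. A prime $q$ is *good* for $\alpha$ if the elements of $\mathcal N(\alpha)$ are pairwise incongruent modulo $q$.

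**Lemma 4.3.** *Some prime $q\le R^C$ is good for at least half of the regular perpendiculars.*

**Proof.** We have $\operatorname{Card}\mathcal N(\alpha)\le CRe^{3hL}\le R^b$ for some constant $b$. The coordinates of the vectors in $\mathcal N(\alpha)$ are at most $Ce^{R+3L}$ in absolute value, and their conjugates are bounded. So the difference of two distinct such vectors has a nonzero coordinate whose norm is at most $e^{CR}$. This difference is divisible by at most $CR$ primes.

Hence at most $CR^{2b+1}$ primes are not good for $\alpha$. There are more than $R^{2b+2}$ primes up to $R^{2b+3}$, and the result follows by averaging. $\square$

We fix such a prime $q$. The *label* of a wall is the residue of its vector modulo $q$.

**Lemma 4.4.** *Let $\alpha,\alpha'$ be regular perpendiculars for which $q$ is good. If the walls that they meet have the same set of labels, then $\alpha=\alpha'$.*

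**Proof.** Let $\Pi_1,\dots,\Pi_l$ be the walls met by $\alpha$, in order, at the points $x_1,\dots,x_l$, and let $x_0=o$. We use primed notation for $\alpha'$. Regularity gives $d(x_{i-1},x_i)\le L$ and $d(x'_{i-1},x'_i)\le L$.

Let $\Pi,\Pi'$ be distinct walls, and let $z\in\Pi'$ be the foot of their common perpendicular. For $x\in\Pi'$, we have
$$\sinh d(x,\Pi)=\sinh d(\Pi,\Pi')\,\cosh d(x,z).$$
By Lemma 4.1, the points of $\Pi'$ within distance $L$ of $\Pi$ therefore form a set of diameter at most $2L$.

We prove by induction on $i\le l'$ that $\Pi'_i=\Pi_i$ and $d(x_i,x_i')\le2L$. Since $d(x_{i-1},x'_{i-1})\le2L$, the point $x'_i$ is within $3L$ of $\alpha$. So the vector of $\Pi'_i$ belongs to $\mathcal N(\alpha)$. Its label is that of some $\Pi_k$, and $q$ is good for $\alpha$, so $\Pi'_i=\Pi_k$.

Exactly $i-1$ walls separate $o$ from $\Pi'_i$, and exactly $k-1$ separate $o$ from $\Pi_k$. Hence $k=i$. The points $x_i,x'_i$ of $\Pi_i$ are both within $L$ of $\Pi_{i-1}$, or of $o$ if $i=1$. So $d(x_i,x'_i)\le2L$, which completes the induction.

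Thus $l'\le l$, and $l=l'$ by symmetry. The two perpendiculars end on the same wall, so they are equal. $\square$

**Proof of Theorem 1.1.** Let $\Gamma'$ be the kernel of reduction modulo $q$ in $\Gamma$. Its index is at most $R^C$. By Theorem 2.2, the diameter $d'$ of $\Gamma'\backslash X$ is at most $C\ln R$.

Let $Z$ be the complement of the walls, and let $V$ be the $\mathbb F_2$-vector space with basis $(\mathcal O/q\mathcal O)^{n+1}$. For $x\in Z$, let $\chi(x)\in V$ be the sum of the basis elements given by the labels of the walls separating $o$ from $x$. Since $\Gamma'$ preserves labels, Equation (3) holds. The map $\chi$ is constant on each block, so $N_\chi(r)\le Ce^{hr}$.

Let $\alpha$ be a regular perpendicular for which $q$ is good, and extend it by $1/2$ beyond its terminal wall. The value of $\chi$ at the new endpoint is the indicator function of the set of labels met by $\alpha$. Lemmas 4.2, 4.3 and 4.4 now give
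$$N_\chi(R+1)\ge ce^{hR},\qquad\text{while}\qquad N_\chi(d')\le R^C.$$

By Equation (4) and Proposition 3.2 with $p=2$, the manifold $\Gamma'\backslash X$ has a cover with diameter at most $R+C\ln R$ and degree at least $R^{-C}e^{hR}$. Taking $R=d-C\ln d$ proves the theorem. $\square$

## 5 Harmonic computations in rank one symmetric spaces

In this section, we construct the substitute for walls. The space $X$ is again real or complex hyperbolic. Let $\Gamma$ be as in Theorem 2.3, with a nonzero morphism $\varphi:\Gamma\to\mathbb Z$.

By Hodge theory, there is a Lipschitz harmonic function $f:X\to\mathbb R$ with $f(\gamma x)=f(x)+\varphi(\gamma)$. For $x,y\in X$, define a smooth function on $\Gamma\backslash G$ by
$$b(x,y):\ \Gamma u\mapsto f(uy)-f(ux).$$
It is bounded by $Cd(x,y)$, and it satisfies
$$b(x,y)+b(y,z)=b(x,z),\qquad \pi(g)b(x,y)=b(gx,gy).$$
Its mean is zero, since some element of $G$ exchanges $x$ and $y$.

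**Lemma 5.1.** *There exists $c_1>0$ such that $\|b(x,y)\|_2^2=c_1d(x,y)+O(1)$.*

**Proof.** The left-hand side is $G$-invariant, so it is a function $\Psi$ of $d(x,y)$. Since $f$ is harmonic, its Laplacian with respect to $y$ is
$$2\int_{\Gamma\backslash G}|df|^2(uy)\,du.$$
This is a positive constant $c$. The divergence theorem gives $a(r)\Psi'(r)=c\int_0^ra$. Hence $\Psi'(r)=c/h+O(e^{-r})$. $\square$

If $x,x',y',y$ lie in this order on a geodesic, then Lemma 5.1 and the polarisation identity give
$$\langle b(x,y),b(x',y')\rangle=c_1d(x',y')+O(1).$$
We fix $c_0>0$ such that this product is at least $4$ when $d(x',y')=c_0$. A *probe* is an oriented geodesic segment $\xi=[x',y']$ of length $c_0$, and we write $b(\xi)=b(x',y')$. The group $G$ acts transitively on probes. So Equation (2) gives
$$|\langle b(\xi),b(\xi')\rangle|\le Ce^{-\kappa r}\tag{5}$$
when the origins of $\xi$ and $\xi'$ are at distance $r$.

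Let $E_j$ be the space of real functions on $\Omega_j$. We endow it with the scalar product $\langle\cdot,\cdot\rangle_j$ of the uniform probability measure, and denote its norm by $\|\cdot\|_j$. The group $\Gamma$ acts orthogonally on $E_j$ by $\pi$. We keep the notation $b(x,y)$ for the restriction of this function to $\Omega_j$.

**Lemma 5.2.** *There exist $\theta,\kappa>0$ such that, for large $j$ and all $x,y,x',y'\in B(o,\theta j)$,*
$$|\langle b(x,y),b(x',y')\rangle_j-\langle b(x,y),b(x',y')\rangle|\le e^{-\kappa j}.$$

**Proof.** If $g\in G$ is at distance $\epsilon\le1$ from the identity, it moves the points of $B(o,r)$ by at most $C\epsilon e^{Cr}$. Hence the product $b(x,y)\,b(x',y')$ has Lipschitz norm at most $Ce^{C\theta j}$. Apply Theorem 2.3, with $\theta$ small enough. $\square$

## 6 Equidistribution and counting of homology classes

We keep the notation of Section 5, and we prove Theorem 1.3. For large $R$, let
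$$j=\lceil\sqrt{R\ln R}\,\rceil,\qquad \ell=\theta j,\qquad k=\lfloor R/\ell\rfloor.$$
Define $\beta:\Gamma\to E_j$ by $\beta(\gamma)=b(o,\gamma o)$. Then
$$\beta(\gamma\gamma')=\beta(\gamma)+\pi(\gamma)\beta(\gamma'),\qquad\|\beta(\gamma)\|_\infty\le C|\gamma|.$$

We shall show that $\beta(\gamma)$ almost determines a typical $\gamma$ with $|\gamma|\le R$. Lemma 5.2 only reaches the much smaller distance $\ell$, so we recover $\gamma$ in $k$ steps.

By Equation (5) and Lemma 5.2, there is $D_0=C\ln R$ such that
$$|\langle b(\xi),b(\xi')\rangle_j|\le R^{-3}$$
for all probes $\xi,\xi'$ in $B(o,\ell)$ whose origins are at least $D_0$ apart.

**Lemma 6.1.** *Let $z\in E_j$ with $\|z\|_j\le CR$. Consider the probes $\xi\subset B(o,\ell)$ such that $|\langle z,b(\xi)\rangle_j|\ge1$. Their origins are covered by $O(R^2)$ balls of radius $D_0$.*

**Proof.** Let $\xi_1,\dots,\xi_m$ be such probes, with origins pairwise at least $D_0$ apart. For suitable signs, we have
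$$m^2\le\Big\langle z,\sum_i\pm b(\xi_i)\Big\rangle_j^2\le CR^2\,(m+m^2R^{-3}).$$
Hence $m=O(R^2)$. A maximal such family provides the centres of the balls. $\square$

**Proposition 6.2.** *The map $\beta$ takes at least $e^{hR-C\sqrt{R\ln R}}$ values on $\{\gamma\in\Gamma:|\gamma|\le R\}$.*

**Proof.** Let $A=\{s\in\Gamma:\ell/2\le|s|\le\ell\}$, which has at least $ce^{h\ell}$ elements by Equation (1). Let $D=D_0+\frac5h\ln R$. For $s\in A$, let $\xi_s$ be the probe contained in $[o,so]$, with the same orientation, that ends at distance $D$ from $so$. By the choice of $c_0$ and Lemma 5.2,
$$\langle\beta(s),b(\xi_s)\rangle_j\ge3.$$

For a word $(s_1,\dots,s_k)\in A^k$, let $z_i=\beta(s_i\cdots s_k)$ and $z_{k+1}=0$. Then $\|z_i\|_j\le CR$ and $z_i=\beta(s_i)+\pi(s_i)z_{i+1}$. Therefore
$$\langle z_i,b(\xi_{s_i})\rangle_j=\langle\beta(s_i),b(\xi_{s_i})\rangle_j+\langle z_{i+1},b(s_i^{-1}\xi_{s_i})\rangle_j.\tag{6}$$
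We call the word *legible* if the last term has absolute value less than $1$ for every $i$.

We first prove that at least half of the words are legible. Fix $i$ and $s_{i+1},\dots,s_k$, which determine $z_{i+1}$. The probe $s_i^{-1}\xi_{s_i}$ lies in $B(o,\ell)$, and its origin is within distance $\ell-D$ of $s_i^{-1}o$. Suppose that the condition fails at $i$. By Lemma 6.1, the point $s_i^{-1}o$ then lies in one of $O(R^2)$ balls of radius $\ell-D+D_0$, which depend only on $z_{i+1}$. By Equation (1), the proportion of such $s_i$ in $A$ is at most
$$CR^2e^{-h(D-D_0)}=CR^{-3}.$$
Summing over the $k\le R$ values of $i$ proves the claim.

We now bound the number of legible words with a given value of $z_1$. For a legible word, Equation (6) gives $\langle z_i,b(\xi_{s_i})\rangle_j\ge2$. By Lemma 6.1, the point $s_io$ lies in one of $O(R^2)$ balls of radius $D_0+D+c_0$, which depend only on $z_i$. Given $z_i$, there are hence at most $R^C$ choices for $s_i$. Moreover, $z_i$ and $s_i$ determine
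$$z_{i+1}=\pi(s_i)^{-1}(z_i-\beta(s_i)).$$
So each value of $z_1$ comes from at most $R^{Ck}$ legible words.

Since $|s_1\cdots s_k|\le k\ell\le R$, the number of values in the statement is at least
$$\tfrac12\,(ce^{h\ell})^kR^{-Ck}\ge e^{h(R-\ell)-Ck\ln R}.$$
Both $\ell$ and $k\ln R$ are $O(\sqrt{R\ln R})$. $\square$

**Proof of Theorem 1.3.** The upper bound follows from the volume of balls. For the lower bound, the hypothesis allows us to choose $\Gamma$ as in Section 5, commensurable with $\pi_1M$.

Let $\Gamma'=\Gamma_j\cap\pi_1M$, which has bounded index in $\Gamma_j$. Passing to a connected cover of degree $m$ multiplies the diameter by at most $2m$. By Theorems 2.2 and 2.3, the diameter $d'$ of $\Gamma'\backslash X$ is therefore at most $Cj$.

The group $\Gamma'$ acts trivially on $E_j$. So the map $\chi(\gamma o)=\beta(\gamma)$, defined on $Z=\Gamma o$, satisfies Equation (3). We have $N_\chi(d')\le e^{Cj}$ by Equation (1). By Equation (4) and Proposition 6.2, the morphism $\beta|_{\Gamma'}$ takes at least $e^{hR-Cj}$ values on $\{\gamma\in\Gamma':|\gamma|\le R+d'\}$.

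These values are integral. Indeed, if $\gamma\in\Gamma'$ and $\Gamma u\in\Omega_j$, then $u\gamma u^{-1}\in\Gamma$ and
$$\beta(\gamma)(\Gamma u)=\varphi(u\gamma u^{-1})\in\mathbb Z.$$
Their coordinates are at most $CR$ in absolute value, so they remain distinct modulo some prime $p=O(R)$.

We apply Proposition 3.2 to $\beta$ modulo $p$. The loss in that proposition is $p^{O(\ln R)}\le e^{Cj}$. We obtain a cover of $\Gamma'\backslash X$, hence of $M$, with diameter at most $R+Cj$ and degree at least $e^{hR-Cj}$. Taking $R=d-C\sqrt{d\ln d}$ completes the proof. $\square$

## 7 Covers of manifolds with hyperbolic fundamental group

In this section, we prove Theorem 1.4. Let $Y$ be the universal cover of $M$, which is Gromov hyperbolic, and let $\Gamma=\pi_1M$. We fix $o\in Y$ and again write $|\gamma|=d(o,\gamma o)$. The entropy $h$ is the exponential growth rate both of the volumes of balls and of the orbit $\Gamma o$. In particular, $\limsup d^{-1}\ln\Delta_M(d)\le h$.

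We may replace $M$ by a finite cover. So we assume that $\Gamma$ acts on a tree $T$ without inversions, with no fixed vertex and with one orbit of edges, and that the stabiliser $H$ of an edge $e$ is separable and quasiconvex. The tree is infinite, so $H$ has infinite index. Let $U$ and $U^*$ be the two half-trees bounded by $e$.

**Lemma 7.1.** *For every $\epsilon\in(0,h)$, there are $L>0$ and a set $A$ of at least $e^{(h-\epsilon)L}$ elements $s\in\Gamma$ with $|s|\le L$, such that the half-trees $sU$ are pairwise disjoint and contained in $U$.*

**Proof.** We first find $g,g^*\in\Gamma$ with $gU\subset U^*$ and $g^*U^*\subset U$. Suppose that $g$ does not exist, and orient each edge $\gamma e$ towards $\gamma U$. Then no vertex has two outgoing edges. A vertex with no outgoing edge would be unique, hence fixed by $\Gamma$. So every edge has a successor, and its stabiliser is contained in that of its successor.

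A separable subgroup is not properly contained in one of its conjugates, since the two have the same image in every finite quotient. So $H$ is the stabiliser of every edge and of every vertex, and $T$ is a line. Being normal, quasiconvex and of infinite index, $H$ is finite. Then $\Gamma$ is elementary, a contradiction. The existence of $g^*$ is proved in the same way.

Next we count edges. The limit set of $H$ is a proper closed subset of $\partial Y$. A large power $g_2$ of a loxodromic element with both fixed points outside this set moves it off itself. Let $g_1=1$. The Gromov products at $o$ between points of $g_1Ho$ and points of $g_2Ho$ are then bounded.

By hyperbolicity, for each $\gamma$ there is $i\in\{1,2\}$ such that the Gromov products between $\gamma^{-1}o$ and the points of $g_iHo$ are at most $C$. This gives
$$|\gamma g_ix|\ge|\gamma|+|x|-C\qquad(x\in H).$$
Consequently, on $\{\gamma: r-1<|\gamma|\le r\}$, the map $\gamma\mapsto\gamma g_ie$ has fibres of bounded size. So for arbitrarily large $r$, there are at least $e^{(h-\epsilon/2)r}$ distinct edges $\gamma e$ with $|\gamma|\le r+C$.

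These edges are within distance $Cr$ of $e$ in $T$. A proportion at least $c/r$ of them lie on the same side of $e$ and at the same positive distance from it. The half-trees that they bound, facing away from $e$, are pairwise disjoint. The one bounded by $\gamma e$ contains $\gamma U$ or $\gamma gU$. If they lie in $U^*$, we translate all of them by $g^*$. This gives $A$, with $L=r+C$ and $r$ large. $\square$

**Lemma 7.2.** *For every $\epsilon\in(0,h)$, there are a finite index subgroup $\Gamma_0$ of $\Gamma$ and a surjective morphism $\psi$ from $\Gamma_0$ to a free group $F$ such that, for large $R$,*
$$\operatorname{Card}\{\psi(\gamma):\gamma\in\Gamma_0,\ |\gamma|\le R\}\ge ce^{(h-\epsilon)R}.$$

**Proof.** Let $A$ and $L$ be given by Lemma 7.1, and let $T_A$ be the finite subtree spanned by $e$ and the edges $se$ for $s\in A$. By separability, there is a normal subgroup $\Gamma_0$ of finite index such that the edges of $T_A$ have distinct images in the finite graph $\Gamma_0\backslash T$. By normality, the same holds for every translate of $T_A$. Let $\psi:\Gamma_0\to F=\pi_1(\Gamma_0\backslash T)$ be the natural surjection.

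To a word $(s_1,\dots,s_k)\in A^k$, associate the geodesic edge path with first edge $e$ and last edge $s_1\cdots s_ke$. It contains all the edges $s_1\cdots s_ie$, in order. Any two consecutive edges of it lie in a common translate of $T_A$. So its projection to $\Gamma_0\backslash T$ is a reduced path.

Suppose that two words first differ at the index $i$. Since the half-trees $sU$ are disjoint, their paths branch inside $s_1\cdots s_{i-1}T_A$. Their projections branch at the same place. We thus obtain $(\operatorname{Card}A)^k$ distinct homotopy classes of paths in $\Gamma_0\backslash T$.

Write $s_1\cdots s_k=\gamma\tau$, with $\gamma\in\Gamma_0$ and $\tau$ in a fixed finite set of coset representatives. The homotopy class is determined by $\psi(\gamma)$ and $\tau$, and $|\gamma|\le kL+C$. The result follows. $\square$

**Proof of Theorem 1.4.** Fix $\epsilon$, and let $\psi:\Gamma_0\to F$ be given by Lemma 7.2. The group $F$ has finite rank, which is at least two because $F$ has exponential growth. We realise it as a finite index subgroup of $\operatorname{SL}_2(\mathbb Z)$, and we fix a basis of it.

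An element $w=\psi(\gamma)$ with $|\gamma|\le R$ is a reduced word of length at most $CR$. Its prefixes are distinct matrices with entries at most $e^{CR}$. They are pairwise incongruent modulo all but $CR^3$ primes. So there is a prime $q\le R^5$ such that, for at least half of these elements $w$, the path spelled by $w$ is simple in the Cayley graph of $F$ modulo $q$.

For $\gamma\in\Gamma_0$, let $\chi(\gamma o)$ be the sum modulo $2$ of the edges of the path spelled by $\psi(\gamma)$ in this graph. A simple path with a given origin is determined by its set of edges. Hence $N_\chi(R)\ge ce^{(h-\epsilon)R}$.

Let $\Gamma'$ be the kernel of $\psi$ modulo $q$. Then Equation (3) holds on $Z=\Gamma_0o$. By Selberg's theorem, the above Cayley graphs are expanders (see [Lub]), so their diameters are $O(\ln q)$. The diameter $d'$ of $\Gamma'\backslash Y$ is therefore at most $C\ln R$, and $N_\chi(d')\le R^C$.

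Equation (4) and Proposition 3.2 with $p=2$ give
$$\Delta_M(R+C\ln R)\ge R^{-C}e^{(h-\epsilon)R}.$$
Since $\epsilon$ is arbitrary, the theorem follows. $\square$

**Remark 7.3.** All our constructions require a finite cover with positive first Betti number. Lattices in quaternionic hyperbolic spaces of dimension at least two, and in the octonionic hyperbolic plane, have property (T) and so have no such cover. We do not know whether the analogue of Theorem 1.2 holds for these spaces. Nor do we know whether the covers in Theorems 1.3 and 1.4 can be chosen regular over $M$.
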